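\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bT}{\mathbf T}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\sz}{sz}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{The Green--Griffiths--Lang conjecture over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a variety of general type over a discretely valued $p$-adic field has a proper closed subset containing every rigid analytic entire curve defined over a finite extension.
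The same subset contains every punctured disc with an essential singularity.
There is no restriction on the dimension, the prime or the reduction type.
The proof replaces ordinary jets by points with values in truncations of the de Rham period ring.
We construct functions of negative degree on these jets, and prove a zero estimate for them which has no analogue for ordinary jets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a $p$-adic field, by which we mean a complete discretely valued field of characteristic zero and residue characteristic $p>0$.
Let $X$ be a smooth, projective, geometrically connected variety over $K$.
An entire curve in $X$ is a non-constant rigid analytic map from the affine line to $X$.

Green and Griffiths \cite{GG} and Lang \cite{Lang} conjectured that all entire curves in a complex variety of general type lie in one proper algebraic subset.
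We prove the corresponding statement over $K$, together with a big Picard theorem.

\begin{thm}[cf.\ Section \ref{sec:main}] \label{thm:main}
Assume that $X$ is of general type.
Then there is a Zariski closed subset $Z\subsetneq X$ such that, for every finite extension $L/K$:
\begin{enumerate}
\item every non-constant rigid analytic map $\mathbf G_{m,L}\to X_L$, and hence every entire curve in $X_L$, has image in $Z_L$;
\item every rigid analytic map from the punctured disc $\{0<|z|\le1\}$ over $L$ to $X_L$ either has image in $Z_L$ or extends across the origin.
\end{enumerate}
\end{thm}

\begin{cor} \label{cor:main}
Let $V$ be a projective variety over $K$ such that all integral subvarieties of $V_{\overline K}$ are of general type.
Then every rigid analytic map $\mathbf G_{m,K}\to V$ is constant, and every rigid analytic map from the punctured disc to $V$ extends across the origin.
\end{cor}

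The case of curves goes back to Berkovich \cite{Ber}, and that of subvarieties of abelian varieties to Cherry \cite{Che}.
Cherry and Ru \cite{CR} showed that jet differentials constrain non-archimedean analytic curves.
Javanpeykar and Vezzani \cite{JV} formulated a non-archimedean Green--Griffiths--Lang conjecture, and Morrow treated subvarieties of semi-abelian varieties and surfaces of irregularity one \cite{Mor1,Mor2}.
Sun \cite{Sun} treated moduli of curves.
Oswal, Shankar and Zhu \cite{OSZ} proved an extension theorem for Shimura varieties of abelian type over $p$-adic fields.
Each of these results uses additional structure, whereas Theorem \ref{thm:main} uses only that the canonical bundle is big.

One limitation should be stated plainly.
Our maps have coefficients in a discretely valued field, and this is used in the inequality \eqref{eq:bounded}.
We do not treat maps with arbitrary coefficients in $\mathbb C_p$, so the conjecture of \cite{JV} over algebraically closed fields is not settled here.

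Over the complex numbers, the conjecture has just been proved for surfaces by Guo, Hou and Xie \cite{GHX1}, and it is open in higher dimension.
The non-density of rational curves, which Theorem \ref{thm:main} also yields, is part of the recent work of OpenAI on Vojta's conjecture \cite{OAI}.
We know that work only through the accounts in \cite{GHX1,GHX2}, and we use none of its results.
We do owe to it the idea that jets of Witt vector type, which go back to Buium \cite{Bui}, can be applied to arbitrary varieties of general type.

Let us describe the proof.
By Demailly's theorem \cite{Dem}, a variety of general type carries negatively twisted jet differentials, and these vanish along entire curves.
The classical obstacle is that a differential equation may have Zariski dense solutions.
We use instead points with values in $B_k=B_{\mathrm{dR}}^+/\xi^{k+1}$.
An element of $B_k$ has expansions $\sum_j[u_j]\xi^j$, and the digits $u_j$ play the role of derivatives.
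The expansion is not unique, and this removes the obstacle.

\begin{thm}[Zero estimate, cf.\ Theorem \ref{thm:zero}]
Let $n\ge1$, $k\ge0$ and $c>0$.
Take sufficiently many integral points of $B_k^{n+1}$ whose images under $\theta$ are in general position.
Then, for all small $\rho$ and all $q\ge1$, no polynomial of degree at most $q$ and Gauss norm one in the digits and their $p$-power roots is bounded by $\rho^{cq}$ on the $\rho$-neighborhoods of all these points.
\end{thm}

The second ingredient is an analogue of Demailly's theorem for these jets (Theorem \ref{thm:aux}).
It uses his concentration argument, in an algebraic form close to Cadorel's \cite{Cad}, and a count of sections in the manner of Siu \cite{Siu}.
An extra argument is needed because the digits satisfy algebraic equations only approximately, and only away from a divisor.
In Section \ref{sec:annuli} we deform maps from large annuli, and show that the auxiliary functions are very small near the jets of an entire curve.
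In Section \ref{sec:main} we compare this bound with the zero estimate.

\bigskip
\paragraph{\textbf{Notations and terminology}}
Until the proof of Theorem \ref{thm:main}, the residue field of $K$ is perfect and $n=\dim X\ge1$.
We write $C$ for the completion of $\overline K$, $\cO$ for its ring of integers and $\kappa$ for its residue field.
A \emph{point} of a $C$-algebra is a $C$-algebra homomorphism to $C$.
Vectors carry the maximum norm.
The Gauss norm of radius $r$ of a Laurent series is $|f|_r$.
Line bundles are written additively.

A \emph{rooted} element of a ring is an element with a compatible system of $p$-power roots.
Thus the rooted elements of $C$ form the tilt $C^\flat$.

We often use that the largest absolute value of a root of $T^N+a_1T^{N-1}+\dots+a_N$ is $\max_l|a_l|^{1/l}$.

\section{Digits in the period ring} \label{sec:digits}

This section recalls the period ring (see \cite{Fon}) and shows that carrying of digits is approximately algebraic.

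Let $A_{\inf}=W(\cO^\flat)$, let $\theta\colon A_{\inf}\to\cO$ be Fontaine's map, and let $\xi=p-[p^\flat]$, which generates $\ker\theta$.
Put $B_k=A_{\inf}[1/p]/(\xi^{k+1})$ and $B_k^\circ=A_{\inf}/(\xi^{k+1})\subset B_k$.
The Teichm\"uller map extends to a multiplicative map $[-]\colon C^\flat\to B_k$.

Every $b\in B_k$ has an \emph{expansion}
\[ b=\sum_{j=0}^k[b_j]\xi^j \]
with rooted \emph{digits} $b_j\in C$: choose roots of $b_0=\theta(b)$, subtract $[b_0]$, divide by $\xi$, and continue.
In any expansion, $b\in B_k^\circ$ if and only if all $|b_j|\le1$.
Multiplying by Teichm\"uller elements, we see that $\|b\|=\max_j|b_j|$ does not depend on the expansion.

Set $w_0=0$ and $w_j=2j-1$ for $j\ge1$.
The same remark, applied to the quotients $B_j$, shows that
\[ \|b\|_\sigma=\max_j|b_j|\sigma^{-w_j}\qquad(\sigma\ge1) \]
is well defined.
These are complete, ultrametric, submultiplicative norms.
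They satisfy
\begin{equation} \label{eq:norms}
\|b\|_\sigma\le\max\big(|\theta(b)|,\|b\|/\sigma\big),\qquad
\|bb'\|_\sigma\le\sigma^{-1}\|b\|_\sigma\|b'\|_\sigma\ \text{ if } b,b'\in\xi B_k .
\end{equation}

The field $\overline K$ embeds canonically in $B_k$.
Since $p=[p^\flat]+\xi$, we have $\|p^N\|\le|p|^{N-k}$ for all $N\in\mathbb Z$.
For $L/K$ finite, $\cO_L$ is a finite module over the Witt vectors of the residue field of $K$, which lie in $A_{\inf}$.
Hence there is $c_L\ge1$, depending on $L$ and $k$, with
\begin{equation} \label{eq:bounded}
\|a\|\le c_L|a|\qquad(a\in L).
\end{equation}

Let $\cR$ be a domain over $C$, graded by $\mathbb Z[1/p]$ (possibly trivially), in which each homogeneous element has a homogeneous $p$-th root.
A \emph{Teichm\"uller sum} of degree $e$ is a finite expression
\[ \Theta=\sum_\nu n_\nu[b_\nu]\xi^{j_\nu}, \]
where $n_\nu\in\mathbb Z$ and the $b_\nu\in\cR$ are rooted and homogeneous of degree $e$.
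It defines a $B_k$-valued function on the points of $\cR$.

\begin{lem} \label{lem:carry}
Let $\Theta$ be as above and let $\delta>0$.
\begin{enumerate}
\item There are rooted $v_0,\dots,v_k\in\cR$ of degree $e$, with $v_0=\theta(\Theta)$, such that at every point and for every $\sigma\ge1$,
\[ \Big\|\Theta-\sum_j[v_j]\xi^j\Big\|_\sigma\le\delta\max_\nu|b_\nu|\sigma^{-w_{j_\nu}} . \]
\item Suppose that the grading is trivial and the $b_\nu$ are bounded functions.
Fix a point $y_0$ and an expansion of $\Theta(y_0)$.
Then there are rooted $v_j\in\cR$, with $v_0=\theta(\Theta)$, such that $\|\Theta-\sum_j[v_j]\xi^j\|\le\delta$ everywhere and the rooted elements $v_j(y_0)$ are the given digits.
\end{enumerate}
\end{lem}

\begin{proof}
First suppose that all $j_\nu=0$ and $\sum n_\nu b_\nu=0$.
Let $\beta=\max|b_\nu|$, a function of the point.
We claim that there are finitely many rooted $t'_l\in\cR$ of degree $e$ with
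\begin{equation} \label{eq:carry}
|t'_l|\le\beta,\qquad\Big\|\Theta+\xi\sum_lp^l[t'_l]\Big\|\le\delta\beta .
\end{equation}

Consider the $C^\flat$-valued functions of the form $t=\sum_\alpha c_\alpha b^\alpha$ that satisfy $|t|\le\beta$.
Here the sum is finite and is computed in $C^\flat$, the $c_\alpha\in C^\flat$ are constants, and the multi-indices have entries in $\mathbb Z[1/p]_{\ge0}$ with sum one.
Let $\mathcal W$ be the set of Witt vectors $\sum_{l\ge0}p^l[s_l]$ in which each $s_l$ is such a function.
By homogeneity of Witt addition, $\mathcal W$ is a group, and it contains $\Theta$.

If $\Psi=\sum p^l[s_l]\in\mathcal W$ is killed by $\theta$, then $|s_0|\le|p|\beta$.
So $t=s_0/p^\flat$ is again such a function, and $\Psi+\xi[t]=p\Psi'$ with $\Psi'\in\mathcal W$ killed by $\theta$.
Iterating gives $\Theta+\xi\sum_{l<N}p^l[t_l]\in p^N\mathcal W$.
The right side has norm at most $|p|^{N-k}\beta$.

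It remains to approximate each $[t]=[t_l]$.
Let $\tau\in\cR$ be the sum of the $p^h$-th roots of the rooted elements $c_\alpha b^\alpha$.
Put $t'=\tau^{p^h}$, with a system of roots passing through $\tau$.
At a given point with $\beta\neq0$, rescale so that $\beta\max|c_\alpha|=1$.
Since $\cO^\flat/p^\flat=\cO/p$, we have $[t^{1/p^h}]\equiv[\tau]$ modulo $I=(p,[p^\flat])=(\xi,[p^\flat])$.
Hence $[t]\equiv[t']$ modulo $I^{h+1}$.
Undoing the rescaling,
\[ \|[t]-[t']\|\le|p|^{h+1-k}\beta\max|c_\alpha| . \]
For $h$ large this proves \eqref{eq:carry}.

For (1), proceed in the order $j=0,\dots,k$.
Let $v_j$ be the sum of the $n_\nu b_\nu$ currently in position $j$, with any system of roots.
By \eqref{eq:carry}, these terms can be replaced by $[v_j]\xi^j$ and terms in position $j+1$ whose entries are no larger.
The error satisfies the required bound, because $w_j$ increases with $j$.

For (2), do the same, and after each step add back the value of the error at $y_0$.
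This is a small constant in $\xi^{j+1}B_k$, hence a Teichm\"uller sum in positions greater than $j$.
The value at $y_0$ is thus kept equal to $\Theta(y_0)$.
If the rooted digits before position $j$ are the prescribed ones, then $v_j(y_0)$ is the prescribed element of $C$.
Multiplying the roots of $v_j$ by roots of unity gives the prescribed roots as well.
\end{proof}

\section{The zero estimate} \label{sec:zero}

Here we show that a function of the digits cannot be very small near too many jets.

Let $R=C[u_{ij}:0\le i\le n,\ 0\le j\le k]$ and $R_\infty=C[u_{ij}^{1/p^\infty}]$.
Both are graded by total degree and carry the multiplicative Gauss norm $\|\cdot\|$.
A point $u$ of $R_\infty$ defines a jet $\tilde u\in B_k^{n+1}$ by $\tilde u_i=\sum_j[u_{ij}]\xi^j$.
For $a\in(B_k^\circ)^{n+1}$ and $\rho\in|C^\times|$ with $\rho\le1$, define the \emph{tube}
\[ \bT(a,\rho)=\{u:\|\tilde u-a\|\le\rho\}. \]
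It lies in the unit polydisc.

\begin{thm} \label{thm:zero}
For every $c>0$ there are an integer $s$ and a dense Zariski open subset $O\subset(\mathbb A_C^{n+1})^s$ with the following property.
Let $a_1,\dots,a_s\in(B_k^\circ)^{n+1}$ with $(\theta a_1,\dots,\theta a_s)\in O$.
Then for all sufficiently small $\rho$, all integers $q\ge1$ and all non-zero $Q\in R_\infty$ of degree at most $q$,
\[ \max_i\sup_{\bT(a_i,\rho)}|Q|>\rho^{cq}\|Q\| . \]
\end{thm}

We eliminate the variables one at a time.
So we allow row $i$ to have its own length $k_i$, and define tubes by measuring row $i$ in $B_{k_i}$.
Fix a row with $k_i\ge1$.
Write $u$ for its last variable and $y$ for the preceding one.
Let $R'_\infty$ and $\bT'$ be the ring and the tubes obtained by omitting $u$.

Let $\epsilon\in C^\flat$ be a compatible system of primitive $p$-power roots of unity.
Then $\omega=\theta(([\epsilon]-1)/\xi)$ is a non-zero element of $\cO$.
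Define an automorphism $\gamma$ of $R'_\infty[u]$ as follows: it multiplies the rooted element $y$ by $\epsilon$, it sends $u$ to $u-\omega y$, and it fixes the roots of the other variables.
It preserves degrees and Gauss norms.
It also preserves every tube, because
\[ [\epsilon y]\xi^{j-1}+[u-\omega y]\xi^j=[y]\xi^{j-1}+[u]\xi^j\quad\text{in }B_j . \]
Let $\cH$ be the completion of $\Frac R'_\infty$.

\begin{lem} \label{lem:separate}
For every $\delta\in(0,1)$ there is $r\in(0,1)$, depending only on $\delta$ and $C$, with the following property.
Let $0\ne Q\in R'_\infty[u]$ have degree at most $q$ in $u$.
Then for some $e\ge1$ there are at most $\delta q^2$ pairs, counted with multiplicity, of a root $\alpha\in\overline\cH$ of $Q$ and a root $\beta$ of $\gamma^eQ$ with $|\alpha-\beta|<r$.
\end{lem}

\begin{proof}
Extend $\gamma|_{R'_\infty}$ to an isometric automorphism $\bar\gamma$ of $\overline\cH$, and put $\phi(\alpha)=\bar\gamma(\alpha)+\omega y$.
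The roots of $\gamma^eQ$ are the images of the roots of $Q$ under the isometry $\phi^e$.

Call an open disc of radius $r$ \emph{heavy} if it contains more than $\delta q/2$ roots of $Q$.
There are at most $h=\lfloor2/\delta\rfloor$ heavy discs.
If some $\phi^e$ maps no heavy disc to a heavy disc, then this $e$ works.
Otherwise, the pigeonhole principle for $1\le e\le h^2+1$ gives a heavy disc $D$ with $\phi^bD=D$ for some $1\le b\le h^2$.

The conjugates of $D$ under $\mathrm{Gal}(\overline\cH/\cH)$ are heavy, so their number $l$ is at most $h$.
They are permuted by $\phi^b$, since $\phi$ normalizes the Galois group.
Choose a point in each conjugate and take the average.
The average is moved by at most $r/|l|$ under $\phi^b$ and under the Galois group.
By Ax's theorem \cite{Ax}, an algebraic element whose conjugates lie within distance $r'$ of it is within $c_pr'$ of $\cH$, where $c_p=|p|^{-p/(p-1)^2}$.
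So there is $\beta\in\cH$ with
\[ |\gamma^b\beta-\beta+b\omega y|\le c_pr/|l| . \]

We finish as in Tate \cite{Tate}.
The elements $y^a$ with $a\in\mathbb Z[1/p]\cap[0,1)$ form an orthonormal basis of $\cH$ over the closed subfield generated by $y$ and the roots of the other variables.
In this basis $\gamma$ is diagonal, so the coefficient of $1$ on the left is $b\omega y$.
Thus $|bl\omega|\le c_pr$.
This is false for $r$ small in terms of $h$.
\end{proof}

\begin{lem} \label{lem:eliminate}
Let $0<c\le1$ and $c'=c^3/1024$.
There is $\rho_0>0$ with the following property.
For every $Q\in R_\infty$ of norm one and degree at most $q$, there are an integer $q'\ge1$ and $Q'\in R'_\infty$ of norm one and degree at most $q'$ such that, for all $a$ and all $\rho\le\rho_0$,
\[ \sup_{\bT(a,\rho)}|Q|\le\rho^{cq}\quad\Longrightarrow\quad\sup_{\bT'(a,\rho)}|Q'|\le\rho^{c'q'} . \]
\end{lem}

\begin{proof}
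Membership in a tube does not depend on the roots of the last variable $u$.
Replace $Q$ by the product of its conjugates over $R'_\infty[u]$, and multiply $q$ by their number.
We may thus assume $Q\in R'_\infty[u]$.

Apply Lemma \ref{lem:separate} with $\delta=c^2/32$.
Let $G(w)=\sum G_lw^l$ be the resultant of $Q(u+w)$ and $(\gamma^eQ)(u)$ with respect to $u$, multiplied by a constant so that $\|G\|=1$.
It has degree at most $q^2$ in $w$, and its coefficients have degree at most $2q^2$.
Let $l\le\delta q^2$ be the number of its roots in $\overline\cH$ of absolute value less than $r$.
Its Newton polygon gives $\|G_l\|\ge r^{q^2}$.

Choose coefficients $Q_*$ of $Q$ and $Q_{**}$ of $\gamma^eQ$ of norm one.
Let $Q'$ be $(Q_*Q_{**})^qG_l$, scaled to have norm one, and let $q'=4q^2$.

Let $b\in\bT'(a,\rho)$.
The values of $u$ for which $(b,u)$ lies in $\bT(a,\rho)$ form a closed disc $D$ of radius $\rho$ in the unit disc.
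Both $Q(b,\cdot)$ and $(\gamma^eQ)(b,\cdot)$ are bounded by $\rho^{cq}$ on $D$.
If one of them has Gauss norm at most $\rho^{cq/2}$, then $|Q'(b)|\le\rho^{cq^2/2}$ and we are done.

Otherwise let $D_1\supset D$ be the closed disc of radius $\rho_1=\rho^{c/4}$.
Each of the two polynomials has norm at least $\rho_1^q\rho^{cq/2}=\rho^{3cq/4}$ on $D_1$.
If it has $\nu$ zeros in $D_1$, its norm on $D$ is at least $\rho^{\nu+3cq/4}$.
Hence $\nu\ge cq/4$.

It follows that $G(b,\cdot)$ is either zero or has at least $c^2q^2/16$ zeros with $|w|\le\rho_1$.
As its Gauss norm is at most one, $|G_l(b)|\le\rho_1^{c^2q^2/32}$.
Therefore
\[ |Q'(b)|\le r^{-q^2}\rho^{c^3q^2/128}\le\rho^{c'q'} \]
as soon as $\rho^{c^3/256}\le r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
We may assume $c\le1$.
Let $c''$ be the result of applying $c\mapsto c'$ exactly $(n+1)k$ times.
Take $s$ and $O$ from Lemma \ref{lem:schwarz}, for $V=\mathbb A^{n+1}$ and a positive rational $\beta<c''$.

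Suppose that $Q$ violates the inequality for a small $\rho$.
Eliminate all $u_{ij}$ with $j\ge1$ by Lemma \ref{lem:eliminate}, and then take the product of the conjugates over $C[u_{00},\dots,u_{n0}]$.
We obtain an ordinary polynomial of Gauss norm one and degree at most some $q''$.
It is bounded by $\rho^{c''q''}$ on the balls of radius $\rho$ around the $\theta a_i$.
Lemma \ref{lem:schwarz} gives $1\le c_1\rho^{c''-\beta}$, with $c_1$ depending only on the points.
This fails for $\rho$ small.
\end{proof}

\section{Jets on the cone} \label{sec:cone}

In this section we fix coordinates on $X$ and approximate the digits of its jets by algebraic functions.

By the reduced fibre theorem \cite{BLR}, after a finite extension of $K$ the variety $X$ has a flat projective model with geometrically reduced special fibre.
Embed this model in $\mathbb P^m$ by a high power of an ample line bundle.
Then the homogeneous coordinate ring $S$ of $X_C$ is normal.
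Enlarging $K$ again, choose general coordinates $x_0,\dots,x_m$, so that $(x_0:\dots:x_n)$ is finite on the model and generically \'etale on its special fibre.

Let $\hX\subset\mathbb A^{m+1}$ be the affine cone over $X$, and let $\pi=(x_0,\dots,x_n)\colon\hX\to\mathbb A^{n+1}$.
The tangent spaces $E_x\subset C^{m+1}$ of $\hX$ at its non-zero points form a vector bundle $E$ of rank $n+1$ on $X$.
The Euler sequence gives
\begin{equation} \label{eq:det}
\det E(1)^\vee=K_X .
\end{equation}

Identify $u_{i0}$ with $x_i$, and put $S_\infty=S\otimes_{C[x_0,\dots,x_n]}R_\infty$.
The extensions $\eta_1,\dots,\eta_r$ of the Gauss norm from $C[x_0,\dots,x_n]$ to $S$ correspond to the components of the special fibre.
Their residue fields are separable over $\kappa(x_0,\dots,x_n)$.
Adjoining $p^e$-th roots of the $u_{ij}$ therefore gives a purely inseparable residue extension of full degree.
Consequently $S_\infty$ is a domain, and the Gauss extension of each $\eta_i$ to $S[u_{ij}:j\ge1]$ extends uniquely to $S_\infty$.

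For $i>n$, let $\Phi_i(x_0,\dots,x_n,x_i)$ be the monic homogeneous minimal equation of $x_i$ over $K[x_0,\dots,x_n]$.
Put $\Delta_i=\partial\Phi_i/\partial x_i$ and $\Delta=\prod\Delta_i$.
The scheme $\{\Phi_i=0\text{ for all }i,\ \Delta\ne0\}$ is \'etale over $\mathbb A^{n+1}$, and $\hX\cap\{\Delta\neq0\}$ is open and closed in it.
In particular $S_\infty[1/\Delta]$ is normal.

Let $b=(x,u)$ be a point of $S_\infty[1/\Delta]$.
There is a unique $\tilde x(b)\in\hX(B_k)$ that lifts $x$ and satisfies $\pi(\tilde x(b))=\tilde u$.
Its $i$-th coordinate, for $i>n$, is obtained from $[x_i]$ by $k$ steps of the iteration
\begin{equation} \label{eq:newton}
T\longmapsto T-[\Delta_i(x)]^{-1}\Phi_i(\tilde u,T),
\end{equation}
for any choice of roots of $x_i$ and $\Delta_i(x)$.

\begin{defin}
The \emph{size} of $b$ is $\sz(b)=\min\{\sigma\ge1:\|\tilde x(b)\|_\sigma\le|x|\}$.
\end{defin}

The size is invariant under scaling of $b$.
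By \eqref{eq:norms}, it is at most $\|\tilde x(b)\|/|x|$.

Let $\mathbb F$ be an algebraic closure of the field of degree zero fractions of $S_\infty$.
In this section and the next, $\cR$ is the subring of $\mathbb F[x_0^{\pm1/p^\infty}]$ generated by the homogeneous elements that are integral over $R$.
It contains $S_\infty$, and Lemma \ref{lem:carry} applies to it.

\begin{prop} \label{prop:digits}
There are $e_0\in\mathbb N$ and $\Lambda\in|C^\times|$ with $\Lambda>1$, depending only on $X$ and $k$, with the following property.
For every $\lambda>0$ there are vectors $v_1,\dots,v_k\in(\Delta^{-e_0}\cR)^{m+1}$, homogeneous of degree one, with $v_{ij}=u_{ij}$ for $i\le n$, such that
\[ \max\big(1,\max_j|v_j|^{1/w_j}\big)=\sz(b),\qquad\operatorname{dist}(v_j,E_x)<\max(\Lambda,\sz(b))^{w_j} \]
at every point of $\cR[1/\Delta]$ lying over a point $b=(x,u)$ with $|x|=1$ and $|\Delta(x)|\ge\lambda$.
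\end{prop}

\begin{proof}
Expanding \eqref{eq:newton} writes each coordinate of $\tilde x$ as a fixed Teichm\"uller sum of degree one.
Its entries are constant multiples of monomials in $x$, $u$ and the $\Delta_i^{-1}$.
In an entry in position $j$, the second indices of the factors $u_{il}$ add up to at most $j$.
Since $w$ is increasing and superadditive, such an entry is $O(\sigma^{w_j})$ on our region whenever $\sigma\ge\sigma_u$, where $\sigma_u=\max(1,\max_{l\ge1}|u_{il}|^{1/w_l})$.

Clear denominators by a fixed power of $[\Delta]$ and apply Lemma \ref{lem:carry}(1).
For any prescribed $\delta\in(0,1)$, we obtain $\tilde v=\sum_{j\ge0}[v_j]\xi^j$ with $v_0=x$, $\pi(\tilde v)=\tilde u$, and
\[ \|\tilde x-\tilde v\|_\sigma\le\delta\qquad(\sigma\ge\sigma_u). \]
Each of the conditions $\|\tilde x\|_\sigma\le1$ and $\|\tilde v\|_\sigma\le1$ implies $\sigma\ge\sigma_u$.
So they are equivalent, which is the first assertion.

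Let $G$ run through a finite set of homogeneous generators of the ideal of $X$ over $K$, and let $\sigma\ge\sz(b)$.
The constants in the rest of the proof depend only on $X$ and $k$.
Since $G(\tilde x)=0$, we have $\|G(\tilde v)\|_\sigma=O(\delta)$.

Now expand $G$ at $[x]$.
By \eqref{eq:norms}, the constant term and the terms of order at least two are $O(1/\sigma)$.
The linear term differs from $\sum_{j\ge1}[dG_x(v_j)]\xi^j$ by $O(1/\sigma)$, since $w_{j+1}>w_j$.
Hence
\[ |dG_x(v_j)|=O\big(\max(\delta,1/\sigma)\big)\,\sigma^{w_j}. \]
As $X$ is smooth and projective, $\operatorname{dist}(v,E_x)=O(\max_G|dG_x(v)|)$ uniformly for $|x|=1$.
Take $\delta$ small, $\Lambda$ large and $\sigma=\max(\Lambda,\sz(b))$.
\end{proof}

\section{Auxiliary functions} \label{sec:aux}

From now on $X$ is of general type.
This section constructs functions of negative degree on the jets of $\hX$.
It is essential that the constants below do not depend on $\lambda$.

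\begin{thm} \label{thm:aux}
There are integers $k,D\ge1$, a rational number $\varepsilon>0$, a constant $c\ge1$ and a non-zero homogeneous multiple $g\in S$ of $\Delta$ of positive degree, with the following property.
For every $\lambda>0$ there are an integer $q\ge1$ and $P\in S_\infty[1/g]$, homogeneous of degree $-\varepsilon q$, such that:
\begin{enumerate}
\item $g^{Dq}P$ is integral over $R$;
\item $|P(b)|\le c^q|x|^{-\varepsilon q}\sz(b)^q$ for all $b=(x,u)$ with $|g(x)|\ge\lambda|x|^{\deg g}$;
\item $|(g^{Dq}P)(b)|\ge c^{-q}$ for some $b$ with all $|u_{ij}|\le1$.
\end{enumerate}
\end{thm}

We use two standard facts about a flat projective $\cO$-scheme with reduced generic fibre.
First, its integral closure in the generic fibre is finite over it and has reduced special fibre \cite{BLR}, \cite[\S4]{BE}.
Second, specialization of cycles commutes with proper push-forward and with first Chern classes \cite{Gub}.

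We also use the basic properties of volumes on projective varieties (cf.\ \cite[\S2.2]{Laz}), which hold in any characteristic.
The volume is continuous and homogeneous on real classes, equals the top self-intersection on nef classes, and is multiplied by the degree under a finite surjection.
On a variety of dimension $e$, one has $h^0(N)\le\vol(N)/e!+o(|N|^e)$ for $N$ in a finitely generated group of line bundles.

\subsection*{A model}
Choose a complete flag of $E$ at the generic point of $X_C$.
Let $X'$ be the closure of its graph in the product of $\mathbb P^m_C$ with a flag variety of $C^{m+1}$.
Take the closure of $X'$ over $\cO$, and let $\cX$ be its integral closure in the generic fibre.
The special fibre $X_0$ of $\cX$ is reduced.

Let $H$ be the pullback of $\cO_{\mathbb P^m}(1)$ to $\cX$.
The bundle $E$ extends to a subbundle $\mathcal E\subset\cO_\cX^{m+1}$ with a complete flag.
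Let $L_0,\dots,L_n$ be the graded pieces of $(\mathcal E\otimes H)^\vee$.
By \eqref{eq:det}, $\sum L_i$ extends the pullback of $K_X$.
Since $K_X$ is big, we can fix $\ell\ge1$ and a non-zero section $\zeta$ of $\ell K_X-2H$ on $X$.

Choose an ample line bundle $A$ on $\cX$ with a section $h$ that vanishes on $X'\cap\{\Delta=0\}$ and on no component of $X_0$.
Let $W$ be the Cartier divisor $\{h=0\}$ on $X_0$.
Write $\vol_W$ for the sum of the volumes on the components of $W$, counted with multiplicity.
The \emph{depth} of a point of $X'(C)$ is $\log\|h\|/\log|p|$, computed with the model metric.
Finally, choose $g$ so that $X'\to X_C$ is an isomorphism over $\{g\ne0\}$ and $h$ has no zero there.

\subsection*{The order of the jets}
Consider the simplex
\[ \Sigma=\Big\{t=(t_{ij})_{0\le i\le n,\,1\le j\le k}:\ t_{ij}\ge0,\ \sum w_jt_{ij}\le1\Big\}. \]
Put $t_i=\sum_jt_{ij}$, and let $\mu$ be its mean on $\Sigma$.
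Set $\varepsilon=\mu/\ell$ and
\[ N_t=\varepsilon H+\sum_i(t_i-\mu)L_i . \]

\begin{lem} \label{lem:concentration}
For $k$ large, and then for every large $\alpha$, there is a rational $\delta>0$ with
\begin{equation} \label{eq:morse}
\int_\Sigma\frac{(N_t+\alpha A)^n\cdot X_0}{n!}\,dt>\int_\Sigma\int_0^{\alpha+\delta}\frac{\vol_W(N_t+\tau A)}{(n-1)!}\,d\tau\,dt .
\end{equation}
\end{lem}

\begin{proof}
For $N$ in the real span of $H,L_0,\dots,L_n$, put
\[ \varphi(N)=N^n\cdot X_0-n\int_0^\infty\big(\vol_W(N+\tau A)-(N+\tau A)^{n-1}\cdot W\big)\,d\tau . \]
The integrand vanishes once $N+\tau A$ is ample.
So $\varphi$ is continuous and positively homogeneous of degree $n$, and $\varphi(H)=H^n\cdot X_0>0$.
For $\alpha$ large and $\delta=0$, the difference of the two sides of \eqref{eq:morse} is $\frac1{n!}\int_\Sigma\varphi(N_t)\,dt$.
It therefore suffices to show that, as $k\to\infty$, $t_i/\mu$ tends to $1$ in every $L^a$ for the uniform probability measure on $\Sigma$.

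Let $Y_j$ be independent exponential variables of mean one, and let $e=(n+1)k+1$.
The formula for the moments of a simplex gives, for $a\in\mathbb N$,
\[ \mathbb E(t_i^a)=\frac{\mathbb E\big((\sum_{j\le k}Y_j/w_j)^a\big)}{e(e+1)\cdots(e+a-1)} . \]
The mean $\sum1/w_j$ of $\sum Y_j/w_j$ tends to infinity, while its higher cumulants stay bounded.
Hence $\mathbb E((t_i/\mu)^a)\to1$ for every $a$, which proves the claim.
\end{proof}

Fix such a $k$.
Let $\bP\to\cX$ be the weighted projective bundle with a scalar coordinate $z$ of weight one and, for $1\le j\le k$, a coordinate in $H^{\oplus(m+1)}$ of weight $w_j$.
Let $\bQ\subset\bP$ be the subbundle where these vector coordinates lie in $\mathcal E\otimes H$.
Its relative dimension over $\cO$ is $d=n+(n+1)k$.
Put
\[ L=\cO_\bP(1)+\varepsilon H-\mu\sum L_i,\qquad F=L+\alpha A . \]
Fix an integer $\alpha$ so that $F$ is ample, and then $\delta$ as in Lemma \ref{lem:concentration}.
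For $M$ divisible enough, the direct image of $ML|_\bQ$ on $\cX$ has a filtration whose graded pieces are the $MN_t$ with $t\in\Sigma\cap\frac1M\mathbb Z^{(n+1)k}$.

\begin{proof}[Proof of Theorem \ref{thm:aux}]
Let $\lambda>0$.
By quasi-compactness, the depth is bounded by some integer $N_1\geq1$ on $\{|g(x)|\ge\lambda|x|^{\deg g}\}$.
Choose an integer $N_2\ge N_1(1+\alpha/\delta)$.
On the points of depth at most $N_2$, the ratio $|\Delta(x)|/|x|^{\deg\Delta}$ has a positive lower bound.
Take the $v_j$ of Proposition \ref{prop:digits} for this bound.

\medskip
\paragraph{Step 1. An algebraic approximation of the space of jets.}
Choose $\Lambda_0\in C$ with $|\Lambda_0|=\Lambda$.
Map the points of $\cR[1/g]$ to $\bP_C$ using $z=1$ and the vectors $\Lambda_0^{-w_j}v_j$.
Let $Y$ be the Zariski closure of the image.
It is irreducible of dimension $d$, it dominates $X'$, and the image contains a dense open subset $Y^\circ$.
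By Proposition \ref{prop:digits}, the points of $Y^\circ$ of depth at most $N_2$ reduce into $\bQ$.

Let $\cX'\to\cX$ be the blow-up of the ideals $(h,p^{N_1})$ and $(h,p^{N_2})$.
They define Cartier divisors $D_1$ and $D_2$ on $\cX'$.
Locally $\cX'$ is the pullback under $h$ of a semistable model of the disc.
Its special fibre is thus a chain $X_0\cup X_1\cup X_2$, in which $X_1$ and $X_2$ are $\mathbb P^1$-bundles over $W$.
A point reduces into $X_0\cup X_1$ exactly when its depth is less than $N_2$.

Take the closure of $Y$ in $\bP\times_\cX\cX'$, and let $\cY$ be its integral closure in $Y$.
Every closed point of $\cY_\kappa$ is the reduction of a point of $Y^\circ$.
So, over $X_0\cup X_1$, the special fibre $\cY_\kappa$ maps finitely into the pullback of $\bQ$.
Both have pure dimension $d$.
The components of $\cY_\kappa$ are therefore of three kinds:
\begin{itemize}
\item \emph{main} components, which cover a component of $\bQ|_{X_0}$;
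\item \emph{middle} components, which cover a component of $\bQ|_{X_1}$;
\item \emph{deep} components, whose generic point lies over $X_2\setminus X_1$.
\end{itemize}

There is a number $\nu>0$ such that the main and the middle components push forward to the cycles $\nu[\bQ|_{X_0}]$ and $\nu[\bQ|_{X_1}]$ respectively.
Indeed, the push-forward of $c_1(\cO_\bP(1))^{d-n}\cap[Y]$ is a positive multiple of $[X']$.
Its specialization is the same multiple of $[\cX'_\kappa]$.
Now compare coefficients along the components of $X_0$ and $X_1$, to which the deep components do not contribute.

\medskip
\paragraph{Step 2. Two counts.}
Let $I_1>I_2$ be the two sides of \eqref{eq:morse}.
Let $M$ be large and divisible.

The free module $H^0(\cY,MF)$ has rank $(F^d\cdot\cY_\kappa)M^d/d!+o(M^d)$.
Since $\cY_\kappa$ is reduced, its reduction embeds in the sum of the spaces of sections on all the components.
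As $F$ is nef, a component $\Gamma$ has $(F^d\cdot\Gamma)M^d/d!+o(M^d)$ independent sections.
So the image on the main components has dimension at least
\begin{equation} \label{eq:count1}
\nu\,\frac{F^d\cdot\bQ|_{X_0}}{d!}M^d-o(M^d)=\nu I_1M^d-o(M^d).
\end{equation}
The equality follows from the filtration by the $MN_t$ and asymptotic Riemann--Roch.

Next put $F'=F-(\alpha+\delta)D_1+\delta D_2$.
It agrees with $F$ on the generic fibre.
On $X_1$, the divisor $D_2$ is linearly equivalent to $A$, and $A-D_1$ is the class of the section $X_1\cap X_2$.
So over $X_1$ we have $F'=L+(\alpha+\delta)(X_1\cap X_2)$.
Expanding in the fibre coordinate $p^{N_1}/h$ shows that the direct image of $MF'$ from $\bQ|_{X_1}$ to $\bQ|_W$ is
\[ \bigoplus_{0\le i\le(\alpha+\delta)M}(ML+iA). \]
Filter again by the $MN_t$ and pass to Riemann sums.
With Step 1 and the behavior of volumes under finite maps, this gives
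\begin{equation} \label{eq:count2}
\sum_{\Gamma\text{ middle}}h^0(\Gamma,MF')\le\nu I_2M^d+o(M^d).
\end{equation}

\medskip
\paragraph{Step 3. A section of $MF'$ that is non-zero on a main component.}
Lift a basis of the image counted in \eqref{eq:count1} to $H^0(\cY,MF)$, and let $V\subset H^0(Y,MF)$ be the $C$-span of the lifts.
The module $V\cap H^0(\cY,MF')$ is saturated in $H^0(\cY,MF')$ and has rank $\dim V$.
By \eqref{eq:count1} and \eqref{eq:count2}, it contains an element $s$ whose reduction is non-zero but vanishes on all the middle components.

Suppose that $s$ also vanishes on all the main components.
At their generic points $F'=F$.
By the choice of $V$, the section $s$ then lies in $\mathfrak m H^0(\cY,MF)$, where $\mathfrak m$ is the maximal ideal of $\cO$.
At the generic point of a deep component, $F'-F$ is the divisor of $p^{\delta N_2-(\alpha+\delta)N_1}$, which is effective.
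So $s$ vanishes there as a section of $MF'$.
Its reduction is then zero on every component, a contradiction.

Over the points of depth at most $N_1$, both $D_1$ and $D_2$ are defined by $h$.
Hence at these points of $Y$,
\begin{equation} \label{eq:sbound}
\|s/h^{\alpha M}\|\le1
\end{equation}
for the model metric of $ML$.

\medskip
\paragraph{Step 4. Descent to $S_\infty$.}
For $M$ large, $s$ is the restriction of a section of $MF$ on $\bP_C$.
Put
\[ P_0=\frac{s\,\zeta^{\varepsilon M}}{z^Mh^{\alpha M}} . \]
This is a rational section of $-\varepsilon MH$.
We view it as an element of $\cR[1/g]$ of degree $-\varepsilon M$.

The section ring of $F$ on $\bP_C$ is finitely generated, and $\Delta^{e_0}v_j$ has entries in $\cR$.
So $g^{DM}P_0\in\cR$ for an integer $D$ independent of $\lambda$ and $M$.
By Proposition \ref{prop:digits}, $\|z\|^{-1}=\max(1,\sz(b)/\Lambda)$ in depth at most $N_2$.
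Thus \eqref{eq:sbound} gives (2), with $q=M$, for the values of $P_0$ at all points of $\cR[1/g]$ over $b$.

Choose a point of $Y^\circ$ reducing to a general point of a main component on which $s$ is non-zero, and normalize $|x|=1$.
There $\|s\|=\|z\|=\|h\|=1$, so $|u_{ij}|\le\Lambda^{w_j}$.
Moreover $|g(x)|$ and $\|\zeta\|$ take their generic values on one of the finitely many components of $X_0$.
Scaling this point into the unit polydisc gives (3) for $P_0$, with $c$ independent of $\lambda$.

Finally, let $\chi_1,\chi_2,\dots$ be the coefficients of the minimal polynomial of $P_0$ over the normal domain $S_\infty[1/g]$.
The roots of its specialization at a point $b$ are exactly the values of $P_0$ at the points over $b$.
So each $\chi_l$ is homogeneous of degree $-\varepsilon lM$ and satisfies (1) and (2) with $q=lM$.
At least one of them satisfies (3), and we take it as $P$.
\end{proof}

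\section{Deformations of annuli} \label{sec:annuli}

We now bound the auxiliary functions near the points that lie on arbitrarily large annuli.
We keep the data $k,D,\varepsilon,c,g$ of Theorem \ref{thm:aux}.

\begin{defin}
A non-zero point $a\in\hX(\overline K)$ is \emph{parabolic} if there is a finite extension $L/K$ with the following property.
For every large $t\in|C^\times|$ there are an annulus $U=\{r_-\le|z|\le r_+\}$ with $r_-<1<r_+$ in $|C^\times|$, and a map $f\colon U\to\hX\setminus\{0\}$ given by Laurent series with coefficients in $L$, such that
\[ f(1)=a,\qquad|f|_{r_-}=|f|_{r_+}=t . \]
\end{defin}

Given such data, let $\mathcal B$ be the Banach algebra of Laurent series $\sum c_lz^l$ with $c_l\in B_k$ and $\|c_l\|r_\pm^l\to0$.
Its norm is the maximum of the numbers $\|c_l\|r_\pm^l$.
For $F\in\mathcal B$ and a rooted point $z\in U(C)$, we can form $F([z])\in B_k$, and $\|F([z])\|\le\|F\|$.
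By \eqref{eq:bounded}, $f$ lies in $\mathcal B^{m+1}$ and $\|f\|\le c_Lt$.

The next lemma is a quantitative smoothness statement for the space of maps from $U$ to $\hX$.
It uses the substitution from Tougeron's implicit function theorem \cite{Tou}.

\begin{lem} \label{lem:deform}
There is an integer $J\ge1$, depending only on $X$, with the following property.
Let $a$ be parabolic with $\Delta(a)\ne0$, let $t$ be large, and let $f$ be as above.
Let $\tilde u\in B_k^{n+1}$ satisfy $\|\tilde u-\pi(a)\|\le t^{-J}$.
Then there is $F\in\mathcal B^{m+1}$ with
\[ \Phi_i(F)=0\ \ (i>n),\qquad\pi F(1)=\tilde u,\qquad\|F\|\le c_Lt . \]
Moreover $\theta F$ maps $U$ to $\hX$, and $|\theta F(z)-f(z)|\le|f(z)|/t$ on $U$.
\end{lem}

\begin{proof}
Put $w=(\tilde u-\pi(a))/\Delta(a)^2$.
We look for $F=f+\Delta(f)y$, with $y_i=\Delta(f)w_i$ for $i\le n$.
For $i>n$, Taylor's formula gives
\[ \Phi_i(F)=\Delta(f)\Delta_i(f)\big(y_i-\Psi_i(f,w,y_i)\big), \]
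where $\Psi_i$ is a fixed polynomial over $K$ lying in the ideal $(w_0,\dots,w_n,y_i^2)$.

View $\Psi_i(f,\cdot,\cdot)$ as a polynomial over $\mathcal B$.
For $t$ large its coefficients have norm at most $t^e$, where $e>\deg\Delta$ depends only on $X$.
Take $J=2e+2$, so that $\|w\|\le t^{-2e-1}$ for $t$ large.
Then $y_i\mapsto\Psi_i(f,w,y_i)$ is a contraction of the ball $\|y_i\|\le t^{-e-1}$.
Its fixed points define $F$.
The two inequalities follow from $\|y\|\le t^{-e-1}$ and $|f(z)|\le t$.

The equations $\Phi_i=0$ define $\hX$ in a neighborhood of $a$, and $|\theta F(1)-a|\le|a|/t$.
So $\theta F$ maps a neighborhood of $1$, and hence all of $U$, to $\hX$.
\end{proof}

\begin{prop} \label{prop:small}
Let $a$ be parabolic, with $g(a)\ne0$ and $\pi(a)\in(B_k^\circ)^{n+1}$.
There is a constant $c_a$ such that for every large $t\in|C^\times|$ there is $\lambda>0$ with the following property.
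If $P\in S_\infty[1/g]$ satisfies Theorem \ref{thm:aux}(2) for $\lambda$ and $q$, then every $u\in\bT(\pi(a),t^{-J})$ lifts to a point $b=(x,u)$ of $S_\infty[1/g]$ with
\[ |x|=|a|,\qquad|P(b)|\le c_a^q\,t^{-\varepsilon q/2}. \]
\end{prop}

\begin{proof}
Fix $t$, $U$ and $f$, and put $\beta=\varepsilon/(2\deg g)$.
Since $f$ has no zero, $|f(z)|$ has a positive lower bound on $U$.
Choose $\lambda'\in|C^\times|$ with $\lambda'\le|g(a)|$ and
\begin{equation} \label{eq:lambda}
c\,c_L\,t\,|f(z)|^{-1-\varepsilon}\lambda'^{\,\beta}\le t^{-\varepsilon/2}\qquad(z\in U).
\end{equation}
Set $\lambda=\lambda't^{-\deg g}$.
Replacing $P$ by a power, we may assume that $\beta q$ is an integer.

Given $u$, take $F$ from Lemma \ref{lem:deform}.
Put $G=g(\theta F)$ and $\Omega=\{z\in U:|G(z)|\ge\lambda'\}$.
For $t$ large we have $|G(1)|=|g(a)|$, so $1\in\Omega$.
We prove the assertion for $b=(\theta F(1),u)$.

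Let $\cR$ now be the integral closure of $\cO(U_C)$ in an algebraic closure of its fraction field, with the trivial grading.
Choose a point $y_0$ over $1$, and roots of $z$ in $\cR$ that are all equal to $1$ at $y_0$.
Let $\delta>0$.
For $i\le n$, truncating $F_i$ gives a Teichm\"uller sum within $\delta$ of $F_i([z])$.
Add to it one Teichm\"uller term and then a constant in $\ker\theta$, both of norm at most $\delta$, so that its image under $\theta$ is $\theta F_i$ and its value at $y_0$ is $\tilde u_i$.

Lemma \ref{lem:carry}(2) now gives rooted $U_{ij}\in\cR$ with
\[ U_{i0}=\theta F_i,\qquad U_{ij}(y_0)=u_{ij},\qquad\Big\|F_i([z])-\sum_j[U_{ij}]\xi^j\Big\|\le\delta . \]
Together with $\theta F$, they define a homomorphism $S_\infty[1/g]\to\cR[1/G]$.
Write $b(y)$ for the image of a point $y$, so that $b(y_0)=b$.

Over $\Omega$, the $|\Delta_i(\theta F)|$ are bounded below.
By \eqref{eq:newton}, $\tilde x(b(y))$ and $F([z])$ are then values of one polynomial at bounded arguments that differ by at most $\delta$.
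For $\delta$ small we get $\|\tilde x(b(y))\|\le c_Lt$.
As $|\theta F(z)|=|f(z)|\le t$, this gives $\sz(b(y))\le c_Lt/|f(z)|$.
Let $\psi\in\cR[1/G]$ be the image of $g^{\beta q}P$.
By the hypothesis on $P$, at every point $y$ over a point $z\in\Omega$,
\begin{equation} \label{eq:psi}
|\psi(y)|\le\big(c\,c_L\,t\,|f(z)|^{-1-\varepsilon}|G(z)|^\beta\big)^q .
\end{equation}

Let $\psi_l\in\cO(U_C)[1/G]$ be the coefficients of the minimal polynomial of $\psi$.
Each $|\psi_l|^{1/l}$ satisfies the bound \eqref{eq:psi} on $\Omega$.
The Shilov boundary of the affinoid $\Omega$ lies in the union of $\{|G|=\lambda'\}$ and the two Gauss points of radii $r_\pm$.
On the first set, the bound is at most $t^{-\varepsilon q/2}$ by \eqref{eq:lambda}.
At the Gauss points, $|f|=t$ and $|G|=O(t^{\deg g})$, so the bound is at most $c_1^qt^{-\varepsilon q/2}$, with $c_1\ge1$ depending only on $X$ and $L$.

The maximum principle for the $\psi_l$ gives $|\psi(y_0)|\le c_1^qt^{-\varepsilon q/2}$.
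It remains to divide by $|g(a)|^{\beta q}$.
\end{proof}

\section{The exceptional set} \label{sec:main}

We combine the previous sections to prove Theorem \ref{thm:main}.

\begin{prop} \label{prop:parabolic}
The parabolic points are not Zariski dense in $\hX$.
\end{prop}

\begin{proof}
Let $d_0=\deg\pi$ and $D'=d_0D\deg g$.
Take $s$ and $O$ from Theorem \ref{thm:zero} for the constant $c_0=\varepsilon/(3JD')$.

Suppose that the parabolic points are dense.
They are stable under multiplication by $\overline K^\times$.
So those with $g(a)\neq0$ and $\pi(a)\in(B_k^\circ)^{n+1}$ are still dense.
Choose such points $a_1,\dots,a_s$ with $(\pi(a_1),\dots,\pi(a_s))\in O$.
The constants $c_2,c_3$ below may depend on these points, but not on $t$.

Let $t$ be large and $\rho=t^{-J}$.
Choose $\lambda$ so small that Proposition \ref{prop:small} applies to every $a_i$.
Take $P$ and $q$ from Theorem \ref{thm:aux}, and put $P_1=g^{Dq}P$.
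The characteristic polynomial of $P_1$ over $\Frac R_\infty$ has degree $d_0$ and coefficients in $R_\infty$.
Let $Q\in R_\infty$ be the norm of $P_1$.
It has degree at most $D'q$.

Put $\|P_1\|=\max_i|P_1|_{\eta_i}$.
At any point of the unit polydisc, all roots of the characteristic polynomial are bounded by $\|P_1\|$.
In particular $\|P_1\|\ge c^{-q}$, by Theorem \ref{thm:aux}(3).

Next we compare the norms $\eta_i$.
The element $P_1$ lies in an extension of $\Frac S[u_{ij}:j\ge1]$ of some finite degree $N$, generated by roots of the $u_{ij}$.
Its norm to that field lies in $S[u_{ij}:j\ge1]$ and has degree at most $ND'q$.
Since each $\eta_i$ extends uniquely, this norm has absolute value $|P_1|_{\eta_i}^N$.
Applying Corollary \ref{cor:harnack} to its coefficients, we get $|P_1|_{\eta_i}\ge c_2^{-q}\|P_1\|$ for every $i$.
Therefore
\[ \|Q\|\ge c_2^{-d_0q}\|P_1\|^{d_0}. \]

Let $u\in\bT(\pi(a_i),\rho)$, and let $b$ be the lift given by Proposition \ref{prop:small}.
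Then $P_1(b)$ is a root of the characteristic polynomial at $u$.
So $|Q(u)|\le|P_1(b)|\,\|P_1\|^{d_0-1}$, and for $t$ large
\[ \frac{|Q(u)|}{\|Q\|}\le c_3^q\,t^{-\varepsilon q/2}\le t^{-\varepsilon q/3}=\rho^{c_0D'q}. \]
This contradicts Theorem \ref{thm:zero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a map over a finite extension of $K$ \emph{exceptional} if it is a non-constant map from $\mathbf G_m$, or a map from the punctured disc that does not extend.
Let $Z$ be the Zariski closure of the images of the rigid points under all exceptional maps.
We must show that $Z\ne X$.

The field $K$ embeds in a $p$-adic field with perfect residue field.
Exceptional maps and Zariski density persist under extension of the base field.
So we may assume that we are in the setting of Section \ref{sec:cone}.

Line bundles on $\mathbf G_{m,L}$ and on the punctured disc over $L$ are trivial \cite{Lazard}.
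Hence an exceptional map lifts to a map $f$ to $\hX\setminus\{0\}$, given by Laurent series over $L$.
We claim that $f(z_0)$ is parabolic for every $z_0\in\overline K^\times$, with $|z_0|<1$ in the case of the disc.
Enlarge $L$ and rescale the variable so that $z_0=1$.

For $\mathbf G_m$, two distinct exponents $i<i'$ occur in $f$, because the map is not constant.
The Gauss norms of $z^{-i-i'}f(z^2)$ tend to infinity both as $r\to0$ and as $r\to\infty$.
Its restrictions to annuli show that $f(1)$ is parabolic.

For the punctured disc, now $\{0<|z|\le r_0\}$ with $r_0>1$, infinitely many negative exponents occur in $f$, since otherwise the map would extend.
Given $t>|f|_1$, choose $l$ with $|z^lf|_{r_0}\ge t$.
We also have $|z^lf|_r\to\infty$ as $r\to0$.
So $|z^lf|_r=t$ for some $r=r_-<1$ and some $r=r_+\in(1,r_0]$.
Again $f(1)$ is parabolic.

By Proposition \ref{prop:parabolic}, the parabolic points lie in a proper closed cone in $\hX$.
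By the identity theorem, this cone contains the image of every such $f$.
Hence $Z\ne X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The Zariski closure of the image of an exceptional map is a geometrically integral subvariety of positive dimension, hence of general type.
The map lifts to a projective resolution of this subvariety, because its source is a smooth curve.
The lift is exceptional and Zariski dense, contrary to Theorem \ref{thm:main}.
\end{proof}

\section{Appendix: a Schwarz lemma}

Let $V\subset\mathbb A_C^N$ be an irreducible closed subvariety of dimension $e\ge2$.
A function on $V$ has degree at most $q$ if it is the restriction of a polynomial of degree at most $q$.
Write $B(a,\rho)$ for the set of points of $V(C)$ within distance $\rho$ of $a$.

\begin{lem} \label{lem:schwarz}
For every rational $\beta>0$ there are an integer $s$ and a dense Zariski open subset $O\subset V^s$ with the following property.
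Let $(a_i)\in O(C)$, and let $|\cdot|_\eta$ be a multiplicative norm on $C[V]$ extending that of $C$.
Then there is $c_1$ such that, for all small $\rho\in|C^\times|$, all $q\ge1$ and all $Q$ of degree at most $q$,
\[ |Q|_\eta\le c_1^q\rho^{-\beta q}\max_i\sup_{B(a_i,\rho)}|Q| . \]
\end{lem}

\begin{proof}
Embed the projective closure $\overline V$ non-degenerately in $\mathbb P^{s+e-1}$ by forms of degree $l$.
Then $s$ grows like $l^e$.
By Bertini's theorem, a general linear subspace $\mathbb P^s$ meets $\overline V$ in an integral curve that spans it.
In the original embedding this curve has degree $l^{e-1}\deg\overline V$, which is less than $\beta s$ for $l$ large.
The tuples that span such a subspace form a dense open subset $O'\subset V^{s+1}$.
Let $O$ be its image in $V^s$.

The norm $\eta$ defines a point $y\in V(C')$, generic over $C$, for some complete algebraically closed extension $C'/C$.
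Then $(a_1,\dots,a_s,y)\in O'$.
So these points lie on an integral curve of degree less than $\beta s$.
Let $\Gamma$ be its normalization, lift the points to $\Gamma$, and let $H_\infty$ be the pullback of the hyperplane at infinity.

The divisor $\beta\sum a_i-H_\infty$ has positive degree.
Hence for some $h\ge1$ there is a rational function $\psi$ on $\Gamma$ with
\[ \psi(y)\ne0,\qquad\operatorname{div}\psi\ge h\Big(H_\infty-\beta\sum a_i\Big). \]
The function $Q^h\psi^q$ has poles only at the $a_i$.

Remove from $\Gamma$ open discs around the $a_i$, of radius a fixed small multiple of $\rho$ in fixed local parameters.
On their boundaries, $|\psi|=O(\rho^{-\beta h})$ and $|Q|\le\sup_{B(a_i,\rho)}|Q|$.
Here we use that the supremum norm of a $C$-affinoid is unchanged by extension to $C'$.
For $\rho$ small, $y$ lies outside the discs.
The maximum principle for $Q^h\psi^q$ gives the inequality.
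\end{proof}

\begin{cor} \label{cor:harnack}
With the notation of Section \ref{sec:cone}, there is a constant $c_1$ such that $|Q|_{\eta_i}\le c_1^q|Q|_{\eta_j}$ for all $i,j$ and all $Q\in S$ of degree at most $q$.
\end{cor}

\begin{proof}
The supremum norm on $\hX\cap\{|x|\le1\}$ is the maximum of the $\eta_i$.
Choose $h\in S$ with $|h|_{\eta_j}=1$ and $|h|_{\eta_i}<1$ for $i\ne j$.
Considering $Qh^l$ for $l$ large, we see that $|Q|\le|Q|_{\eta_j}$ on $\{|x|\le1,\ |h|=1\}$.
This subset of $\hX(C)$ is non-empty and open, hence Zariski dense.
Apply Lemma \ref{lem:schwarz} to $\eta_i$, with points $a_1,\dots,a_s$ in this subset and a fixed small $\rho$.
\end{proof}

\end{document}
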